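\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Hm}{H_{\min}}
\newcommand{\Ex}{\mathrm{Ext}}
\newcommand{\eps}{\varepsilon}

\title{Two-source extractors for entangled sources of low entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer two basic questions about extracting randomness from the outcomes of two local measurements on an entangled state, assuming only that neither party can guess the outcome of the other. This is the setting of quantum measurement adversaries, introduced by Aggarwal, Boddu, Jain and Obremski.
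\begin{itemize}
\item The known extractors for two $n$-bit sources in this model require the two min-entropies to add up to at least $n$. We show that this is not necessary. For every $\gamma\in(0,1)$ there are $\delta>0$ and an explicit extractor for min-entropies $(1-\delta)n$ and $n^{\gamma}$, with error $2^{-n^{\Omega(\gamma)}}$. The second min-entropy can be lowered to $2^{O(\sqrt{\log n})}$, while the first source is still allowed to lose $n^{1-o(1)}$ bits.
\item In the quantum Markov model, every classical two-source extractor remains secure. We show that this fails badly here. There is a classical extractor for min-entropy $O(\log(n/\eps))$ and error $\eps$ whose output has constant bias on entangled sources of min-entropy $n-O(\log(n/\eps))$.
\end{itemize}
The proofs combine alternating extraction, semidefinite duality and a dimension-free moment estimate for random projections.
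\end{abstract}

\section{Introduction}

A two-source extractor is a function which turns two independent, weakly random strings into almost uniform bits. Chor and Goldreich \cite{CG} proved that the inner product is an extractor for $n$-bit sources whose min-entropies $k_1,k_2$ add up to somewhat more than $n$. This threshold was overcome in 2005 by Raz \cite{Raz}, who handled $k_1=0.51n$ and $k_2=O(\log n)$, and by Bourgain \cite{Bou}, who handled two sources of entropy rate slightly below $1/2$. Chattopadhyay and Zuckerman \cite{CZ} later reached polylogarithmic entropy with polynomially small error. For recent progress on smaller errors, see Li \cite{Li} and Doron and Goodman \cite{DG}.

Much less is known when the devices producing the two strings are entangled. Several models of quantum side information have been studied \cite{KK,CLW,APS}. Aggarwal, Boddu, Jain and Obremski \cite{ABJO} unified them by introducing the \emph{quantum measurement adversary}, and a closely related model was proposed by Sandfuchs, Ferradini and Renner \cite{SFR}. We use the following formulation in terms of min-entropy, compare \cite{BJK}. All Hilbert spaces are finite-dimensional and all logarithms are binary.

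An \emph{entangled pair} consists of a unit vector $\psi\in\cH_A\otimes\cH_B$, a projective measurement $(P_x)$ on Alice's space $\cH_A$, and a projective measurement $(Q_y)$ on Bob's space $\cH_B$. The outcomes are denoted by $X$ and $Y$. For a state $\sum_x|x\rangle\langle x|\otimes\rho_x$ with classical part $X$ and quantum part $B$, we write $\Hm(X|B)\geq k$ if there is a density matrix $\sigma$ such that $\rho_x\preceq2^{-k}\sigma$ for all $x$. Equivalently, no measurement of $B$ guesses $X$ with probability above $2^{-k}$ \cite{KRS}. In an entangled pair, this defines $\Hm(X|B)$ through $\rho_x=\tr_A(P_x\psi\psi^*P_x)$, and $\Hm(Y|A)$ is defined symmetrically.

Given a function $f$ with values in $\{0,1\}^m$, put $\psi_{xy}=(P_x\otimes Q_y)\psi$. The \emph{error of $f$ against Alice} is the trace distance between the state
\[\sum_{x,y}|f(x,y)\rangle\langle f(x,y)|\otimes\tr_B(\psi_{xy}\psi_{xy}^*)\]
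and the state obtained by replacing its first register with an independent uniform string. Thus the output is compared to uniform given $X$ and everything else that Alice holds. The error against Bob is defined in the same way. We call $f$ an \emph{entanglement-proof $(k_1,k_2,\eps)$-extractor} if both errors are at most $\eps$ whenever $\Hm(X|B)\geq k_1$ and $\Hm(Y|A)\geq k_2$.

The inner product is entanglement-proof with essentially its classical parameters \cite{ABJO}, see also \cite{SFR}. To the best of our knowledge, no construction goes below the threshold of Chor and Goldreich, and not even the existence of such a function was known. The usual union bound for a random function is not available, since the dimension of the state is unrestricted.

\begin{problem}\label{prob:main}
Is there an entanglement-proof extractor for two $n$-bit sources with $k_1+k_2\leq(1-\Omega(1))n$?
\end{problem}

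Our main result gives a positive answer, with a second source of very small entropy.

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. Let $n\geq2$, let $2^{C\sqrt{\log n}}\leq k\leq n$ and put $\delta=2^{-C\log n/\log k}$. Then there is an entanglement-proof $\big((1-\delta)n,\,k,\,2^{-k^{1/11}}\big)$-extractor
\[f:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^{\lfloor k/10\rfloor}\]
which is computable in time polynomial in $n$.
\end{theorem}

For $k=n^\gamma$ with $\gamma\in(0,1)$ fixed, $\delta$ is a positive constant, which settles Problem~\ref{prob:main}. At the other end of the range, a source of entropy $2^{O(\sqrt{\log n})}$ makes up for a loss of $n/2^{O(\sqrt{\log n})}$ bits in the first source. For the inner product, the entropy of the second source has to exceed this loss. Theorem~\ref{thm:main} is a counterpart of Raz's theorem, but it does not match his parameters, and it does not cover two sources of rate below $1/2$.

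\subsection{Classical extractors on entangled sources}

One might hope to deduce such results from the classical ones. Indeed, Arnon-Friedman, Portmann and Scholz \cite{APS} proved that every classical two-source extractor with one output bit is secure in the quantum Markov model, with $\log(1/\eps)$ additional bits of entropy and error $O(\sqrt\eps)$.

\begin{problem}\label{prob:lift}
Is every classical two-source extractor entanglement-proof, with a moderate loss in the parameters?
\end{problem}

For seeded extractors, a failure against quantum side information was found by Gavinsky, Kempe, Kerenidis, Raz and de Wolf \cite{GKKRW}. For two sources, we consider the following function.

\medskip
\noindent\textbf{Construction 1.} For $x,y\in\{0,1\}^n$, independently choose standard Gaussian vectors $u_x\in\mathbb{R}^D$ and uniform vectors $v_y\in\{\pm D^{-1/2}\}^D$. Let $f(x,y)=\sign\langle u_x,v_y\rangle$.
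\medskip

For a suitable $D$, this function needs only the optimal order of entropy classically, and yet it is broken by entangled sources of almost full entropy. Hence the answer to Problem~\ref{prob:lift} is negative.

\begin{theorem}\label{thm:separation}
There is a constant $C$ with the following property. Let $\eps\in(0,1/2)$ and suppose that $k=C\log(n/\eps)\leq n$. Then there is $f:\{0,1\}^n\times\{0,1\}^n\to\{\pm1\}$ such that
\begin{itemize}
\item[(1)] $|\E f(X,Y)|\leq\eps$ for all independent classical sources $X,Y$ of min-entropy at least $k$, and
\item[(2)] $\Pb[f(X,Y)=1]\geq0.89$ for some entangled pair with $\Hm(X|B),\Hm(Y|A)\geq n-k$.
\end{itemize}
\end{theorem}

\noindent\textbf{Organization.} Section~\ref{sec:sep} contains the short proof of Theorem~\ref{thm:separation}. In Section~\ref{sec:block} we describe one step of a recursive construction, and analyse it assuming that some block of $X$ has high entropy. Section~\ref{sec:boost}, which contains the main new argument, removes this assumption. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:rec} and list some remaining questions in Section~\ref{sec:open}.

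\section{A classical extractor broken by entanglement}\label{sec:sep}

Small submatrices of the matrix in Construction 1 behave like uniformly random ones. On the other hand, the whole matrix correlates with the entrywise square of a matrix of low rank. We use the latter as the matrix of amplitudes of a state, as in the work of Ambainis, Schulman, Ta-Shma, Vazirani and Wigderson \cite{ASTVW} on quantum sampling.

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Let $N=2^n$, $K=\lceil20n/\eps^2\rceil$ and $D=100nK^4$. If $C$ is large, then so is $n$, and $K\leq N$. Write $g_{xy}=\langle u_x,v_y\rangle$.

By Hoeffding's inequality, with probability at least $0.9$ we have $|\langle v_y,v_{y'}\rangle|\leq1/(2K^2)$ for all $y\neq y'$. Condition on such vectors $v_y$. The rows of $(g_{xy})$ are now independent. Any $K$ entries of a row form a Gaussian vector whose covariance matrix has eigenvalues between $\lambda_-=1-\frac1{2K}$ and $\lambda_+=1+\frac1{2K}$. Its density is therefore at most $(\lambda_+/\lambda_-)^{K/2}\leq2$ times that of $K$ independent centred Gaussians of variance $\lambda_+$. It follows that the average of $f$ on a fixed $K\times K$ submatrix exceeds $\eps$ in absolute value with probability at most $2^{K+1}e^{-\eps^2K^2/2}$. There are at most $2^{2nK}$ such submatrices, so with probability at least $0.9$ this happens for none of them. Every source of min-entropy at least $\log K$ is a mixture of uniform distributions on sets of size $K$, and (1) follows.

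We now drop the conditioning. Each $g_{xy}$ is a standard Gaussian, and two entries sharing neither a row nor a column are independent. For a standard Gaussian $g$ we have $\E(1+g)^2=2$ and $\E[(1+g)^2\sign g]=2\sqrt{2/\pi}>1.59$. By Chebyshev's inequality and a union bound, with probability $1-o(1)$,
\[1.99N^2\leq\sum_{x,y}(1+g_{xy})^2\leq2.01N^2,\qquad\sum_{x,y}(1+g_{xy})^2f(x,y)\geq1.58N^2,\qquad\max_{x,y}(1+g_{xy})^2\leq16n.\]
Fix an outcome satisfying these inequalities and (1). Let $\psi$ be the unit vector proportional to $\sum_{x,y}(1+g_{xy})|x\rangle|y\rangle$, measured in the standard bases. Then $\E f(X,Y)\geq1.58/2.01>0.78$, so $\Pb[f(X,Y)=1]\geq0.89$.

The matrix $(1+g_{xy})$ has rank at most $D+1$. Hence all of Bob's states $\rho_x$ are supported on one subspace of dimension at most $D+1$. If $\sigma$ is the maximally mixed state on it, then $\rho_x\preceq(D+1)\Pb[X=x]\,\sigma\preceq16n(D+1)2^{-n}\sigma$. Thus $\Hm(X|B)\geq n-O(\log(n/\eps))$, and the same argument applies to $Y$.
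\end{proof}

\section{Extraction from one good block}\label{sec:block}

The plan is to cut half of $X$ into $t$ blocks and to apply a smaller extractor to each block together with $Y$. If one block has high entropy, then one of the $t$ outputs is almost uniform, although we do not know which. We then merge the outputs in pairs until one remains, spending only $t^{O(1)}$ bits of the entropy of $Y$.

The ingredients of this section have classical origins. Repeated merging of a somewhere random source goes back to Rao \cite{Rao} and Barak, Rao, Shaltiel and Wigderson \cite{BRSW}. The merging step is a form of alternating extraction \cite{DP,DW}, close to Cohen's flip-flop \cite{Coh}. Its analysis through Uhlmann's theorem follows Boddu, Jain and Kapshikar \cite{BJK}.

\subsection{Tools and parameters}

A function $\Ex:\{0,1\}^n\times\{0,1\}^d\to\{0,1\}^m$ is a \emph{quantum-proof seeded $(k,\eps)$-extractor} if the following holds. Whenever $\Hm(V|B)\geq k$ and $S$ is an independent uniform seed, the state of $(\Ex(V,S),S,B)$ is within trace distance $\eps$ of the state in which the output is replaced by an independent uniform string. We need two such extractors, due to De, Portmann, Vidick and Renner \cite{DPVR} and to Tomamichel, Schaffner, Smith and Renner \cite{TSSR}, respectively.

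\begin{theorem}[\cite{DPVR,TSSR}]\label{thm:seeded}
There are polynomial-time quantum-proof seeded $(m+O(\log(1/\eps)),\eps)$-extractors with $n$ input bits, $m$ output bits and any $\eps\in(0,1/2)$, whose seed length is
\[\text{(a)}\ \ O(\log^2(n/\eps)\log n),\qquad\qquad\text{(b)}\ \ O(m+\log(n/\eps)).\]
\end{theorem}

We also use the purified distance, see \cite{Tom}. It is a metric which does not increase under channels, and for two states at trace distance $\eps$ it lies between $\eps$ and $\sqrt{2\eps}$. By Uhlmann's theorem, given two states and a purification or an extension of the first, the second has a purification or an extension at the same purified distance.

Throughout Sections~\ref{sec:block} and~\ref{sec:boost}, $n$ is the length of $Y$, and $t$ is a sufficiently large power of two with $\log n\leq\sqrt t$. We put
\[d=t^3,\qquad\Lambda=5td,\qquad\eta=2^{-t}.\]
By Theorem~\ref{thm:seeded}(a), for inputs of any length up to $n$ there is a quantum-proof seeded $(j+d,\eta^2/2)$-extractor $\Ex_j$ with seed length $d$ and $j$ output bits. We abbreviate $\Ex_d$ to $\Ex$.

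\subsection{Exchanging messages}

Fix an entangled pair. For the analysis, we imagine that Alice and Bob run a deterministic communication protocol on their outcomes. If $\tau(x,y)$ is the transcript so far, the current state is
\[\psi_\tau=\sum_{x,y}\psi_{xy}\otimes|\tau(x,y)\rangle|\tau(x,y)\rangle,\]
where each party holds one copy of the transcript. A variable $R$ is \emph{held by Bob} if it is a function of $Y$ and the transcript. Consider the state of $(R,A)$ obtained by measuring $R$ in $\psi_\tau$, where $A$ is Alice's whole current system. We say that $R$ is \emph{$\alpha$-hidden} if this state is within purified distance $\alpha$ of a product state in which $R$ is uniform. We say that $R$ \emph{has entropy $h$ up to $\alpha$} if it is within purified distance $\alpha$ of a state with $R$ classical and $\Hm(R|A)\geq h$. The same terms apply to variables held by Alice, and the next two lemmas also hold with the parties exchanged.

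\begin{lemma}\label{lem:message}
Let $R$ be held by Bob.
\begin{itemize}
\item[(1)] A message from Alice preserves the properties of being $\alpha$-hidden and of having entropy $h$ up to $\alpha$.
\item[(2)] If $R$ has entropy $h$ up to $\alpha$ and Bob sends $c$ bits, then $R$ has entropy $h-c$ up to $\alpha$ afterwards.
\end{itemize}
\end{lemma}
\begin{proof}
In (1), Alice's new system is obtained from her old one by a channel. In (2), her system is extended by a classical register $M$, and the state of $(R,A)$ is unchanged. Let $\rho'$ be a state within distance $\alpha$ of the latter, with $\rho'_r\preceq2^{-h}\sigma$. Extend it to $(R,A,M)$ by Uhlmann's theorem and measure $R$ and $M$, which does not increase the distance. Then $\rho'_{r,m}\preceq\rho'_r\preceq2^{-h}\sigma$, and the product of $\sigma$ with the uniform distribution on $M$ witnesses entropy $h-c$.
\end{proof}

\begin{lemma}\label{lem:switch}
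Suppose that Bob holds an $\alpha$-hidden variable $S\in\{0,1\}^d$, and that Alice holds a variable $V$ which has entropy $j+d$ up to $\beta$. After Bob sends $S$, the variable $\Ex_j(V,S)$ is held by Alice and is $(2\alpha+\beta+\eta)$-hidden.
\end{lemma}
\begin{proof}
Let $\varphi$ be the state after the message. Its marginal on Alice's side is the state of $(S,A)$. By the triangle inequality, this is within distance $2\alpha$ of the product of the uniform distribution with the marginal of $\psi_\tau$ on $A$. That product is purified by
\[\varphi'=\psi_\tau\otimes2^{-d/2}\sum_s|s\rangle|s\rangle.\]
By Uhlmann's theorem, $\varphi$ is within distance $2\alpha$ of $U\varphi'$ for some unitary $U$ on Bob's side.

Let Alice measure $V$ and her copy of $S$. In $\varphi'$ the seed is uniform and independent of $V$ and of Bob's old system. So the output, together with Bob's side, is within distance $\beta+\eta$ of a product state with uniform output. This remains true after applying $U$, and passing to $\varphi$ adds at most $2\alpha$.
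\end{proof}

\subsection{Merging}

Let $4t^6<L\leq n$ and $\ell=\lfloor L/(2t)\rfloor$, so that $L/4\leq t\ell\leq L/2$. For $x\in\{0,1\}^L$, let $x_1,\dots,x_t$ be its first $t$ consecutive blocks of length $\ell$. We write $\overline r$ for the first $d$ bits of a string $r$.

\medskip
\noindent\textbf{Construction 2.} Let $g:\{0,1\}^\ell\times\{0,1\}^n\to\{0,1\}^\Lambda$. On input $(x,y)$, start with the $t$ \emph{rows} $g(x_1,y),\dots,g(x_t,y)$. In each of $\log t$ rounds, group the rows into consecutive pairs. For a pair $(r,r')$, compute
\begin{align*}
a&=\Ex(x,\overline r),&b&=\Ex(r,a),&c&=\Ex(x,b),\\
a'&=\Ex(x,\overline{r'}),&b'&=\Ex_{2td}(y,a'),&c'&=\Ex(x,\overline{b'}),
\end{align*}
then $v=\Ex(r,c)\oplus\Ex(b',c')$ and $w=\Ex(x,v)$, and replace the pair by the row $\Ex_\Lambda(y,w)$. When a single row $r$ remains, write $\Ex_{d+m}(y,\Ex(x,\overline r))=(s,z)$ with $s\in\{0,1\}^d$, and output
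\[f(x,y)=z\oplus\Ex_m(x,s).\]

\begin{lemma}\label{lem:merge}
Let $t^{-1/5}\leq\delta\leq1/2$, $\kappa\geq t^7$ and $m\leq\min\{\kappa/2,L/10\}$. Suppose that $g$ has error at most $2^{-\delta t}$ against Alice for min-entropies $(1-\delta)\ell$ and $\kappa$. Then $f$ has error at most $2^{-\delta t/3}$ against both parties on every entangled pair such that
\begin{equation}\label{eq:good}
\Hm(Y|A)\geq\kappa,\qquad\Hm(X|B)\geq3L/4,\qquad\Hm(X_i|B)\geq(1-\delta)\ell\ \text{ for some }i.
\end{equation}
\end{lemma}
\begin{proof}
First Alice sends $X_i$, and then the other $t-1$ blocks. Now Bob holds all rows. By the assumption on $g$, applied to the coarser measurement with outcome $X_i$, and by Lemma~\ref{lem:message}(1), the $i$-th row is $\alpha_0$-hidden, where $\alpha_0=2^{(1-\delta t)/2}\geq\eta$. We show that Bob holds a hidden row after every round.

A round consists of six phases, each carried out for all pairs of rows at once:
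\[\text{Bob sends }\overline r,\overline{r'};\quad\text{Alice sends }a,a';\quad\text{Bob sends }b,\overline{b'};\quad\text{Alice sends }c,c';\quad\text{Bob sends }v;\quad\text{Alice sends }w.\]
Each phase uses at most $td$ bits, and below we let Bob send at most $\Lambda$ additional bits per round. Apart from the blocks, the whole protocol thus uses fewer than $t^5$ bits. By Lemma~\ref{lem:message}, $X$ always has entropy $L/4-t^5$ and $Y$ always has entropy $\kappa-t^5$. This suffices for every extraction from $X$ or $Y$.

In each phase we apply Lemma~\ref{lem:switch} to one seed, which we let the party send first. By Lemma~\ref{lem:message}(1), the extracted variable stays hidden during the rest of the phase. If $\alpha\geq\eta$ bounds all errors so far, the new error is at most $4\alpha$, so we suppress the errors for now. Let $(r,r')$ be the pair containing the hidden row.

\medskip
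\noindent\textbf{Case 1: $r$ is hidden.} Then so is $\overline r$, and hence $a$ is hidden after the first phase. At this point $r$ has entropy $4td$, so $b$ is hidden after the second phase and $c$ is hidden after the third. At the end of the third phase, let Bob also send the whole string $b'$ of this pair. The row $r$ still has entropy $\Lambda-4td\geq2d$, so $\Ex(r,c)$ is hidden after the fourth phase. Since $\Ex(b',c')$ is determined by the transcript, $v$ is hidden.

\medskip
\noindent\textbf{Case 2: $r'$ is hidden.} Then $a'$ is hidden after the first phase. At the end of that phase, let Bob also send the whole row $r$ of this pair. Now $b'$ is hidden after the second phase and $c'$ is hidden after the third. At this point $b'$ has entropy $td\geq2d$, so $\Ex(b',c')$ is hidden after the fourth phase. Since $\Ex(r,c)$ is determined by the transcript, $v$ is hidden.

\medskip
In both cases $w$ is hidden after the fifth phase. After the sixth, Bob holds all new rows and the one coming from $(r,r')$ is hidden.

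When one row $r$ remains, Bob sends $\overline r$ and Alice sends $\Ex(X,\overline r)$, after which $(s,z)$ is hidden. Bob then sends $s$. The string $z$ remains hidden, because $(s,z)$ was jointly close to uniform, and Alice holds the hidden variable $\Ex_m(X,s)$. Each party therefore holds one summand of $f(X,Y)$, while the other summand is hidden from that party. Measuring one's own outcome, adding one's own summand and discarding the transcript is a channel which preserves uniformity and independence of the output.

We used Lemma~\ref{lem:switch} exactly $6\log t+3$ times. Hence both errors of $f$ are at most $2\cdot4^{6\log t+3}\alpha_0=128t^{12}\alpha_0\leq2^{-\delta t/3}$, where we used $\delta t\geq t^{4/5}$.
\end{proof}

\section{Superpositions of good blocks}\label{sec:boost}

Classically, a source of high entropy rate is close to a mixture of sources each having a good block, so Lemma~\ref{lem:merge} would finish the analysis. With quantum side information, such decompositions produce superpositions, as in the work of K\"onig and Renner \cite{KR}. Since the side information is here measured to obtain $Y$, components with different good blocks can interfere, and Lemma~\ref{lem:merge} does not control these cross terms.

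We deal with this in three steps. Semidefinite duality turns Lemma~\ref{lem:merge} into a bad subspace of Bob's space for each value of each block. A moment estimate shows that projecting to the bad subspace of a random block shrinks any state of high entropy. Finally, we expand the error along a sequence of random blocks, halving the uncontrolled part at every step.

We begin with two preparations. The first is a smoothing statement of a standard kind, compare \cite{TSSR}, which makes the entropy of $Y$ independent of the state.

\begin{lemma}\label{lem:smooth}
If $\Hm(Y|A)\geq\kappa+2t$, then there is a subspace $\cK\subseteq\cH_B$, with orthogonal projection $\Gamma$, such that $\|\psi-\Gamma\psi\|\leq2^{-t}$ and $\Gamma Q_y\Gamma\preceq2^{-\kappa}\Gamma$ for all $y$. Consequently, for any space $\cH$ on Alice's side, every unit vector of $\cH\otimes\cK$ satisfies $\Hm(Y|A)\geq\kappa$.
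\end{lemma}
\begin{proof}
Let $\rho_y=\tr_B(Q_y\psi\psi^*Q_y)\preceq2^{-\kappa-2t}\sigma$. Inverting $\sigma$ on its support, take a Schmidt decomposition $\varphi=(\sigma^{-1/2}\otimes I)\psi=\sum_js_j\,a_j\otimes b_j$. Let $\cK$ be spanned by the $b_j$ with $s_j\geq2^{-t}$. Then
\[\|\psi-\Gamma\psi\|^2=\sum_{s_j<2^{-t}}s_j^2\langle a_j,\sigma a_j\rangle\leq2^{-2t}.\]
Every unit vector $b\in\cK$ equals $(a^*\otimes I)\varphi$ for some $a$ with $\|a\|\leq2^t$, and so $\|Q_yb\|^2=\langle a,\sigma^{-1/2}\rho_y\sigma^{-1/2}a\rangle\leq2^{-\kappa}$. For a unit vector of $\cH\otimes\cK$, it follows that Alice's unnormalized state given $y$ is at most $2^{-\kappa}$ times her marginal.
\end{proof}

The second is a formula for the error. A \emph{test} is a family of operators $0\preceq T_z\preceq I$, $z\in\{0,1\}^m$, all acting on the space of one party. With $T=2^{-m}\sum_zT_z$, its \emph{advantage} is
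\begin{equation}\label{eq:adv}
\sum_x\langle P_x\psi,G_xP_x\psi\rangle,\qquad\text{where }G_x=\sum_yQ_y\big(T_{f(x,y)}-T\big)Q_y.
\end{equation}
The error against that party is the maximum advantage of a test. Replacing $T_z$ by $I-T_z$ changes the sign of the advantage. Each $G_x$ is Hermitian with $\|G_x\|\leq1$, so replacing $\psi$ by $\Gamma\psi$ changes \eqref{eq:adv} by at most $2^{1-t}$.

\begin{lemma}\label{lem:boost}
Let $L,\ell$ be as in Section~\ref{sec:block}, let $t^{-1/5}\leq\delta\leq1/2$ and $\delta'=10^{-5}\delta$. Suppose that $f:\{0,1\}^L\times\{0,1\}^n\to\{0,1\}^m$ has error at most $\eps=2^{-\delta t/3}$ against both parties on every entangled pair satisfying \eqref{eq:good}. Then $f$ is an entanglement-proof $((1-\delta')L,\kappa+2t,2^{-\delta't})$-extractor.
\end{lemma}
\begin{proof}
Fix a pair with $\Hm(X|B)\geq(1-\delta')L$ and $\Hm(Y|A)\geq\kappa+2t$, and a test for either party. Let $\cK$ be given by Lemma~\ref{lem:smooth}. From now on, $G_x$ denotes the compression of the operator in \eqref{eq:adv} to $\cH_A\otimes\cK$. Put $h=3L/4+1$ and $h'=(1-\delta)\ell+1$.

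\begin{claim}\label{cl:dual}
For each $i\in[t]$ there are positive semidefinite operators $V_{i,x}$ and $W_{i,s}$ on $\cK$, where $x\in\{0,1\}^L$ and $s\in\{0,1\}^\ell$, such that
\[\pm G_x\preceq I\otimes(4\eps I+V_{i,x}+W_{i,x_i}),\qquad\sum_xV_{i,x}\preceq4\eps2^hI,\qquad\sum_sW_{i,s}\preceq4\eps2^{h'}I.\]
\end{claim}
\begin{proof}
Consider the problem of maximizing $\sum_x\tr(G_x\omega_x)$ over positive semidefinite operators $\omega_x$ on $\cH_A\otimes\cK$ and $\sigma,\sigma'$ on $\cK$, subject to $\tr\sigma\leq1$, $\tr\sigma'\leq1$ and
\[\sum_x\tr\omega_x\leq1,\qquad\tr_A\omega_x\preceq2^{-h}\sigma\ \text{ for all }x,\qquad\sum_{x:\,x_i=s}\tr_A\omega_x\preceq2^{-h'}\sigma'\ \text{ for all }s.\]
We first show that its value is at most $2\eps$. Any family $(\omega_x)$ of total trace one defines an entangled pair: take $\sum_x|x\rangle\otimes\varphi_x$, where $\varphi_x$ purifies $\omega_x$, give both new registers to Alice, and let her measure the first one. In this pair $\Hm(Y|A)\geq\kappa$ by Lemma~\ref{lem:smooth}, and our test has advantage $\sum_x\tr(G_x\omega_x)$.

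Now take a feasible family, put $\theta=1-\sum_x\tr\omega_x$, and fix a density matrix $\omega$ on $\cH_A\otimes\cK$. The families $(\omega_x+\theta2^{-L}\omega)$ and $(2^{-L}\omega)$ both have total trace one. Since $h\leq L$ and $h'\leq\ell$, both have $\Hm(X|B)\geq h-1$ and $\Hm(X_i|B)\geq h'-1$. So they satisfy \eqref{eq:good}, and subtracting gives $|\sum_x\tr(G_x\omega_x)|\leq2\eps$.

The program is strictly feasible. By strong duality there are $a\geq0$ and $V_x,W_s\succeq0$ with $G_x\preceq I\otimes(aI+V_x+W_{x_i})$ for all $x$, and
\[a+2^{-h}\Big\|\sum_xV_x\Big\|+2^{-h'}\Big\|\sum_sW_s\Big\|\leq2\eps.\]
The same holds for $-G_x$, and we add the two dual solutions.
\end{proof}

Let $\Pi_{i,s}$ be the spectral projection of $W_{i,s}$ for the eigenvalues above $8\eps$. For uniform $s$ we have
\begin{equation}\label{eq:rare}
\E_s\Pi_{i,s}\preceq2^{-\delta\ell}I.
\end{equation}

We work with families $u=(u_x)$ of vectors in $\cH_A\otimes\cK$, and write
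\[\|u\|^2=\sum_x\|u_x\|^2,\qquad F(u,v)=\sum_x\langle u_x,G_xv_x\rangle,\qquad\Pi_iu=(\Pi_{i,x_i}u_x)_x,\qquad\Pi_i^\perp u=u-\Pi_iu.\]
Say that $u$ has \emph{deficiency at most $D$} if $\|u\|\leq1$ and there is a density matrix $\sigma$ on $\cK$ with $\tr_A(u_xu_x^*)\preceq2^{D-L}\sigma$ for all $x$. In that case $\Pi_iu$ has deficiency at most $D+\ell$, because $\Pi_{i,x_i}\sigma\Pi_{i,x_i}\preceq\sum_s\Pi_{i,s}\sigma\Pi_{i,s}$ and the right-hand side has trace at most $2^\ell$. The same is true of $\Pi_i^\perp u$. Let $\Delta=\lceil\delta'L\rceil$, and note that
\[2t+1\leq\Delta,\qquad2\Delta\leq L-h,\qquad35\Delta\leq\delta\ell t/512.\]

\begin{claim}\label{cl:good}
If $u,v$ have deficiency at most $2\Delta-\ell$, then $|F(\Pi_i^\perp u,\Pi_i^\perp v)|\leq16\eps$ for every $i$.
\end{claim}
\begin{proof}
If $\pm G\preceq R$, then $G=R^{1/2}SR^{1/2}$ with $\|S\|\leq1$, and hence $|\langle a,Gb\rangle|\leq\frac12(\langle a,Ra\rangle+\langle b,Rb\rangle)$. By Claim~\ref{cl:dual}, it therefore suffices to show that $w=\Pi_i^\perp u$ satisfies
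\[\sum_x\big\langle w_x,(4\eps I+V_{i,x}+W_{i,x_i})w_x\big\rangle\leq16\eps,\]
and likewise for $v$. The first term contributes at most $4\eps$. As $w$ has deficiency at most $2\Delta$, the second contributes at most $2^{2\Delta-L}\cdot4\eps2^h\leq4\eps$. The third contributes at most $8\eps$ by the definition of $\Pi_{i,s}$.
\end{proof}

\begin{claim}\label{cl:shrink}
If $u$ has deficiency at most $2\Delta$ and $i\in[t]$ is uniform, then $\E_i\|\Pi_iu\|\leq\frac14\|u\|+\eps$.
\end{claim}
\begin{proof}
Let $b\in\cK$ be a unit vector and let $x$ be uniform, so that its blocks are independent. If the sequence $i_1,\dots,i_p$ takes $q$ distinct values, then
\begin{equation}\label{eq:word}
\E_x\big\|\Pi_{i_p,x_{i_p}}\cdots\Pi_{i_1,x_{i_1}}b\big\|^2\leq2^{-\delta\ell q}.
\end{equation}
Indeed, let $j$ be the last position at which a new value appears. The projections after position $j$ do not increase the norm. The vector obtained before position $j$ does not depend on $x_{i_j}$, so averaging over this block gains a factor $2^{-\delta\ell}$ by \eqref{eq:rare}. Thus \eqref{eq:word} follows by induction on $q$.

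Put $M_x=\frac1t\sum_i\Pi_{i,x_i}$ and $p=4\Delta$. A uniform sequence in $[t]^p$ takes at most $t/512$ values with probability at most $2^t\cdot2^{-9p}$. Expanding $M_x^p$ and using convexity together with \eqref{eq:word}, we get
\[\E_x\langle b,M_x^{2p}b\rangle=\E_x\|M_x^pb\|^2\leq2^{t-9p}+2^{-\delta\ell t/512}.\]
Since $0\preceq M_x\preceq I$, we have $M_x\preceq\frac1{16}I+(16M_x)^{2p}$. The bound on the deficiency now gives
\[\E_i\|\Pi_iu\|^2=\sum_x\langle u_x,M_xu_x\rangle\leq\frac{\|u\|^2}{16}+2^{2\Delta+8p}\big(2^{t-9p}+2^{-\delta\ell t/512}\big)\leq\frac{\|u\|^2}{16}+2^{1-\Delta}.\]
As $2^{1-\Delta}\leq2^{-2t}\leq\eps^2$, the claim follows by taking square roots.
\end{proof}

Let $J=\lfloor2\delta't\rfloor$, so that $J\ell\leq\Delta$. We prove by induction on $j\leq J$ that all $u,v$ of deficiency at most $2\Delta-j\ell$ satisfy
\begin{equation}\label{eq:ind}
|F(u,v)|\leq2^{-j}\|u\|\|v\|+18(2^j-1)\eps.
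\end{equation}
For $j=0$ this is the Cauchy--Schwarz inequality. For $j\geq1$, write
\[F(u,v)=F(\Pi_i^\perp u,\Pi_i^\perp v)+F(\Pi_iu,v)+F(\Pi_i^\perp u,\Pi_iv).\]
Apply Claim~\ref{cl:good} to the first term and the induction hypothesis to the other two. Averaging over $i$ and using Claim~\ref{cl:shrink}, we obtain
\[|F(u,v)|\leq16\eps+2^{1-j}\Big(\frac{\|u\|\|v\|}2+2\eps\Big)+36(2^{j-1}-1)\eps,\]
which implies \eqref{eq:ind}.

Finally, the family $u_x=P_x\Gamma\psi$ has deficiency at most $\Delta\leq2\Delta-J\ell$. Since $\eps\leq2^{-2J}$, the advantage of our test is at most $2^{-J}+18\cdot2^J\eps+2^{1-t}\leq21\cdot2^{-J}\leq2^{-\delta't}$.
\end{proof}

\section{The recursion}\label{sec:rec}

Lemmas~\ref{lem:merge} and~\ref{lem:boost} together multiply the length of the first source by about $2t$. They lose a constant factor in $\delta$, and require only $2t$ more bits of entropy in $Y$. To start the recursion, we take a first source short enough to serve as a weak seed.

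\begin{lemma}\label{lem:base}
There is an absolute constant $\delta_0\in(0,1/2]$ such that the following holds, with $t$ and $\Lambda$ as in Section~\ref{sec:block}. If $t^5\leq L\leq4t^6$ and $\kappa\geq t^7$, then some polynomial-time function $g:\{0,1\}^L\times\{0,1\}^n\to\{0,1\}^\Lambda$ has error at most $2^{-\delta_0t}$ against Alice for min-entropies $(1-\delta_0)L$ and $\kappa+2t$.
\end{lemma}
\begin{proof}
If $\delta_0$ is small enough, Theorem~\ref{thm:seeded}(b) gives a quantum-proof seeded $(\kappa,2^{-2\delta_0L})$-extractor with $\Lambda$ output bits and a seed which we may pad to length $L$. Let $g(x,y)$ be its value on input $y$ and seed $x$.

Fix a pair with the stated entropies and a test $(T_z)$ for Alice. Apply Lemma~\ref{lem:smooth} and put $u_x=P_x\Gamma\psi$. There is a density matrix $\sigma$ on $\cK$ with $\tr_A(u_xu_x^*)\preceq2^{(\delta_0-1)L}\sigma$ for all $x$. If $\varphi\in\cH\otimes\cK$ purifies $\sigma$, this means that $u_x=2^{(\delta_0-1)L/2}(C_x\otimes I)\varphi$ for some contractions $C_x:\cH\to\cH_A$. Therefore
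\[\sum_x\langle u_x,G_xu_x\rangle=2^{\delta_0L}\,\E_x\sum_y\big\langle\varphi,\big(C_x^*(T_{g(x,y)}-T)C_x\otimes Q_y\big)\varphi\big\rangle.\]
In the state $\varphi$, the outcome $Y$ has min-entropy at least $\kappa$ given $\cH$. The expectation is the advantage of the seed-dependent test $(C_x^*T_zC_x)$ against the seeded extractor, so it is at most $2^{-2\delta_0L}$. Hence the error is at most $2^{-\delta_0L}+2^{1-t}\leq2^{-\delta_0t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t$ be the power of two with $k^{1/8}/2<t\leq k^{1/8}$. The assumptions give $\log n\leq(\log k)^2/C^2$ and $\log k\geq C^2$. So, if $C$ is large, then $t$ is large and $\log n\leq\sqrt t$.

Starting from $n>4t^6$, repeatedly replace $L$ by $\lfloor L/(2t)\rfloor$ until it is at most $4t^6$. List the resulting lengths as $L_0<\dots<L_r=n$. Then $L_0\geq t^5$ and
\[1\leq r\leq\frac{8\log n}{\log k}\leq\frac{8\log k}{C^2}.\]
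Put $\delta_j=10^{-5j}\delta_0$ and $\kappa_j=k/2+2t(j+1)$. For large $C$ we have $\delta_r\geq t^{-1/5}$, $\delta_r\geq2^{-C\log n/\log k}$, and $t^7\leq k/2\leq\kappa_j\leq k$ for all $j\leq r$.

Let $f_0$ be given by Lemma~\ref{lem:base} with $L=L_0$ and $\kappa=k/2$. For $j=1,\dots,r$, obtain $f_j$ from $g=f_{j-1}$ by Construction 2 with $L=L_j$, taking $m=\Lambda$ if $j<r$ and $m=\lfloor k/10\rfloor$ if $j=r$. In each case $m\leq\min\{\kappa_{j-1}/2,L_j/10\}$. By Lemmas~\ref{lem:merge} and~\ref{lem:boost} and induction, $f_j$ is an entanglement-proof $((1-\delta_j)L_j,\kappa_j,2^{-\delta_jt})$-extractor for every $j\geq1$.

Since $\delta_rt\geq t^{4/5}\geq k^{1/11}$, the function $f_r$ has the required parameters. Computing $f_j$ takes $t$ calls to $f_{j-1}$ and polynomial additional time. As $t^r\leq n$, the total time is polynomial in $n$.
\end{proof}

\section{Open problems}\label{sec:open}

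Our analysis reveals a fixed part of $X$. That part must contain entropy, and some entropy must remain once it is revealed. Neither source offers such a part when both rates are below $1/2$, and by Theorem~\ref{thm:separation} the classical results in this range cannot be transferred as a black box.

\begin{problem}
Is there an entanglement-proof $(0.49n,0.49n,0.1)$-extractor for two $n$-bit sources, explicit or not?
\end{problem}

It is also unclear whether the loss of a constant factor in $\delta$ at each level of the recursion can be avoided. A positive answer to the next question would bring the entangled setting close to Raz's theorem.

\begin{problem}
Are there a constant $\delta>0$ and entanglement-proof $((1-\delta)n,(\log n)^{O(1)},0.1)$-extractors for two $n$-bit sources?
\end{problem}

\end{document}
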